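# Equidistribution of products over many primes, adelic measure rigidity, and quadratic forms in codimension one

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathbf G$ be a semisimple $\mathbb Q$-group, and prescribe one non-integral element of $\mathbf G(\mathbb Q_p)$ of bounded size for each prime in a set of polynomial density. We prove that short products of these elements, applied to any starting point in $\mathbf G(\mathbb A)/\mathbf G(\mathbb Q)$, equidistribute with a power saving unless there is a rational obstruction of small height. The elements may have finite order. We deduce a measure rigidity theorem for regular diagonalizable adelic actions on all such quotients, with no entropy hypothesis. We also deduce a local-global principle for representations of definite quadratic forms in codimension one, for discriminants composed of small primes.

## 1. Introduction

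This paper concerns equidistribution problems in which no single place needs to carry any dynamics. We start with the arithmetic example.

Let $Q$ be a positive definite quadratic form on $\mathbb Z^n$ with integral Gram matrix, and let $q$ be such a form in $k<n$ variables. Write $\operatorname{disc}(q)$ for the determinant of $q$ and $\min(q)$ for its least non-zero value. Aka, Musso and Wieser [AMW, §1.2] ask about the distribution of the subspaces in
$$\mathcal H_Q(q)=\{L\in \mathrm{Gr}_{n,k}(\mathbb Q): Q|_{L\cap\mathbb Z^n}\text{ is equivalent to }q\}.$$
Deciding whether this set is non-empty is the local-global problem for primitive representations.

**Remark 1.1** (Earlier work). For $\min(q)$ large, local-global principles were proved by Hsia, Kitaoka and Kneser [HKK] when $n\ge 2k+3$, and by Ellenberg and Venkatesh [EV] in bounded codimension. Einsiedler, Lindenstrauss, Mohammadi and Wieser [ELMW] treat all cases with $n-k\ge3$. In codimension two there are the theorem of Duke and Schulze-Pillot [DS] for $k=1$ and, under two splitting conditions, that of Kim, Wieser and Yang [KWY] for $k=2$. The dynamical proofs use the action of the stabilizer $\mathrm{SO}_{n-k}$ of a representation.

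**Remark 1.2** (Codimension one). For $n-k=1$ the stabilizer is finite, and the principle fails in general. If $Q$ is unimodular and $\operatorname{disc}(q)$ is an odd prime, at most one class in the genus of $Q$ represents $q$; see §7.2. Some hypothesis on the factorization of $\operatorname{disc}(q)$ is therefore unavoidable.

**Theorem 1.3** (Codimension one). *Let $n\ge3$, $\varepsilon>0$ and $B\ge1$. Let $q$ be a form in $n-1$ variables which is represented by some form in the spinor genus of $Q$. Suppose that*

- *$D=\operatorname{disc}(q)$ is square-free and its prime factors are at most $(\log D)^B$, and*
- *$\min(q)\ge D^\varepsilon$.*

*If $D$ is large in terms of $Q,\varepsilon,B$, then $Q$ represents $q$. The number of representations is $\asymp_Q2^{\omega(D)}$, where $\omega(D)$ counts the prime factors of $D$. For smooth $\phi$ on $\mathrm{Gr}_{n,n-1}(\mathbb R)$,*
$$\frac1{|\mathcal H_Q(q)|}\sum_{L\in\mathcal H_Q(q)}\phi(L)=\int\phi+O_{Q,\varepsilon,B,\phi}\big((\log D)^{-1/8}\big),$$
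*where the integral is taken against the $\mathrm{SO}_Q(\mathbb R)$-invariant probability measure.*

**Remark 1.4** (Sums of three squares). For these $D$ and $q$, the integer points on the sphere $x^2+y^2+z^2=D$ whose orthogonal lattice is the *prescribed* form $q$ equidistribute. In [AES, BBR] the orthogonal lattice is averaged over. Our sets correspond to cosets of the $2$-torsion in a class group and have $D^{o(1)}$ elements. The approach to sparse equidistribution through $L$-functions [MV] needs subgroups of size at least $D^{1/4}$, even under the Riemann hypothesis.

### 1.1. The equidistribution theorem

Let $\mathbf G<\mathrm{SL}_N$ be a non-trivial connected semisimple $\mathbb Q$-group, $\Gamma=\mathbf G(\mathbb Q)$ and $X=\mathbf G(\mathbb A)/\Gamma$. Let $\mathbf G(\mathbb A)^+$ be the image of the adelic points of the simply connected cover. For $f\in C_c^\infty(X)$ let $\bar f$ be the orthogonal projection of $f$ to the $\mathbf G(\mathbb A)^+$-invariant functions. If $\mathbf G$ is simply connected, then $\bar f=\int_Xf$.

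Decompose the rational Lie algebra $\mathfrak g$ into $\mathbb Q$-simple ideals $\mathfrak g_i$ and fix an adapted basis. It gives norms on the exterior powers of $\mathfrak g$ at every place. For $g\in\mathbf G(\mathbb A)$ and a rational subspace $W\subset\mathfrak g$ with Plücker vector $w$, set
$$H(g,W)=\prod_v\|g_v.w\|_v,\qquad \operatorname{ht}(g\Gamma)=\max_W H(g,W)^{-1}.$$

Call a family of elements $a_p\in\mathbf G(\mathbb Q_p)$, $p\in\mathcal P$, **$(P,\delta)$-admissible** if

1. $\mathcal P$ is a set of at least $P^\delta$ primes in $[P^\delta,P]$,
2. the entries of $a_p$ have $p$-adic absolute value at most $P$, and
3. $\operatorname{Ad}(a_p)$ preserves none of the lattices $\mathfrak g_i(\mathbb Z_p)$.

For $I\subset\mathcal P$ put $a_I=\prod_{p\in I}a_p\in\mathbf G(\mathbb A)$. The following is our main result.

**Theorem 1.5** (Equidistribution of products). *For $0<\delta<1$ there is $A=A(\mathbf G,\delta)$ with the following property. Let $\beta>0$ and $f\in C_c^\infty(X)$, and let $P$ be large in terms of $\mathbf G,\delta,\beta,f$. Put $k=\lceil(\log P)^A\rceil$. For every $(P,\delta)$-admissible family and every $x=g\Gamma$ with $\operatorname{ht}(x)\le P$, one of the following holds.*

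**(E)** $\displaystyle\Big|\binom{|\mathcal P|}{k}^{-1}\sum_{I\subset\mathcal P,\ |I|=k}(f-\bar f)(a_Ix)\Big|\le P^{-\delta/4}.$

**(O)** *There is a rational subspace $W\subset\mathfrak g$, not an ideal, with*
$$H(g,W)\le\exp\big((\log P)^{A+2}\big)\qquad\text{and}\qquad H(a_{\mathcal P}g,W)\le P^{\beta|\mathcal P|}.$$

An alternative such as (O) is needed. If all $g_p^{-1}a_pg_p$ fix the Plücker vector of $W$, then all points $a_Ix$ lie in one closed orbit of its stabilizer. Equidistribution of Hecke points [COU] averages over *all* neighbours of a given type at $p$. Here a single neighbour is prescribed at each prime, in an arbitrary way.

### 1.2. Measure rigidity

A cocharacter is *regular* if its centralizer is a maximal torus.

**Theorem 1.6** (Rigidity without entropy). *Let $\mathcal P$ be a set of primes with $|\mathcal P\cap[1,t]|\ge t^\theta$ for some $\theta>0$ and all large $t$. For $p\in\mathcal P$ let $\chi_p:\mathbb G_m\to\mathbf G$ be a regular cocharacter over $\mathbb Q_p$. Assume that the weights of the $\chi_p$ are uniformly bounded and that almost all $\chi_p$ are defined over $\mathbb Z_p$. Let $\Lambda$ be generated by the elements $a_p=\chi_p(p)\in\mathbf G(\mathbb Q_p)$. Then every $\Lambda$-invariant ergodic probability measure $\mu$ on $X$ satisfies one of the following.*

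1. *$\mu$ is invariant under $\mathbf G(\mathbb A)^+$. For simply connected $\mathbf G$ this says that $\mu$ is the Haar measure.*
2. *For $\mu$-almost every $g\Gamma$ there is a $\mathbb Q$-subgroup $\mathbf L\subsetneq\mathbf G$ such that $g^{-1}\Lambda g\subset\mathbf L(\mathbb A)$, the set $g\mathbf L(\mathbb A)\Gamma$ is closed, and $\mu$ is supported on it.*

**Corollary 1.7.** *Let $e_1,\dots,e_n$ be integers with sum zero. Suppose that no non-empty proper subfamily has sum zero, and that the differences $e_i-e_j$, $i\ne j$, are pairwise distinct. Then the Haar measure is the only probability measure on $\mathrm{SL}_n(\mathbb A)/\mathrm{SL}_n(\mathbb Q)$ invariant under $\operatorname{diag}(p^{e_1},\dots,p^{e_n})\in\mathrm{SL}_n(\mathbb Q_p)$ for every prime $p$. In particular, the adelic diagonal group acts uniquely ergodically.*

**Remark 1.8.** Lindenstrauss [Li] proved unique ergodicity of the adelic diagonal group for $\mathrm{SL}_2$. Einsiedler and Lindenstrauss [EL, Theorems 1.6 and 1.7] refined this for $\mathrm{SL}_2$ over number fields. That approach passes through the classification of measures of positive entropy, which Theorem 1.6 does not use. Theorem 1.6 allows any semisimple group, a rank one action at each place, and a very thin set of places.

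### 1.3. The method and further questions

Moving $a_Ix$ back to a fundamental domain produces an element $\gamma_I\in\Gamma$. For a further prime $p$, the residue of $\gamma_I$ modulo a power of $p$ decides which Hecke neighbour of $a_Ix$ the point $a_pa_Ix$ is. So it suffices to show that these residues are uniform for most $p$.

To do so we split $I$ into boundedly many blocks of rapidly decreasing size. After each block we condition on the position of the point, at exactly the precision needed to run the later blocks. This costs much less randomness than the block contains, and it turns $\gamma_I$ into a product of *independent* elements. Expansion in finite groups then applies.

Several ingredients are borrowed. Section 2 follows Bourgain and Gamburd [BG], and Lemma 3.1 uses the height function of Eskin and Margulis [EM]. Passing from characteristic zero to most primes by counting divisors of a determinant is in the spirit of the larger sieve and of [BrG]. Conditioning to create independence appears, in another setting, in the appendix to [MOW]. For an abelian relative of Theorem 1.5, with several residues per prime, see [KS].

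We say nothing about actions at finitely many places, and we do not determine the measures in case 2 of Theorem 1.6. It would be interesting to know whether Theorem 1.3 holds whenever $\omega(D)\ge(\log D)^\varepsilon$.

### 1.4. Organization of the paper

Part 1 proves Theorem 1.5. The inputs about finite groups and about heights are in §2 and §3, the main argument is in §4, and §5 concludes. Part 2 deduces Theorem 1.6 and Corollary 1.7 in §6, and Theorem 1.3 in §7.

### 1.5. Notation

Put $K_p=\mathbf G(\mathbb Q_p)\cap\mathrm{SL}_N(\mathbb Z_p)$. A prime is *large* if it exceeds a bound depending on the fixed data. For large $p$ the group $K_p$ is hyperspecial and preserves our norms. We write $g.w$ for the adjoint action and its exterior powers, and $\mathfrak n(W)=\{Y\in\mathfrak g:[Y,W]\subset W\}$.

The number $H(g,W)$ is the covolume of a primitive sublattice of a Euclidean lattice attached to $g$. Hence
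$$H(g,W\cap W')\,H(g,W+W')\le H(g,W)\,H(g,W').\tag{1.1}$$
Also $H(g\gamma,W)=H(g,\gamma.W)$ for $\gamma\in\Gamma$, and ideals have height $1$.

Let $K$ be an open product subgroup of $\prod_pK_p$ preserving the norms. By reduction theory [PR, Chapters 4 and 5] there is a finite set $\mathcal R\subset\mathbf G(\mathbb A_f)$, with trivial components at large primes, such that every $y\in X$ can be written as
$$y=\kappa h\varrho\,\Gamma,\qquad \kappa\in K,\quad \varrho\in\mathcal R,\quad h\in\mathbf G(\mathbb R),\quad\|h\|\ll\operatorname{ht}(y)^{O(1)}.\tag{1.2}$$
In particular, for $T\ge1$,
$$\#\{W:H(g,W)\le T\}\ll(T\operatorname{ht}(g\Gamma))^{O(1)}.\tag{1.3}$$

Fix a right-invariant Riemannian metric on $\mathbf G(\mathbb R)^\circ$ and let $\mathcal B_\eta$ be the ball of radius $\eta$ about the identity. The *size* of $\gamma\in\Gamma$ is the maximum of the least common denominator and the absolute values of its entries. Random choices are uniform unless stated otherwise.

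# Part 1. Equidistribution of products

## 2. Random products modulo prime powers

In this section $p$ is large. Let $\mathbf G(\mathbb F_p)^+$ be the subgroup generated by the elements of order $p$, and let $K_p^+$ be its preimage in $K_p$. We use the following standard facts.

- The group $\mathbf G(\mathbb F_p)^+$ is perfect and has bounded index. It generates $\mathbf G(\mathbb F_p)$ together with the centralizer of a maximal split torus.
- The Lie algebra $\mathfrak g(\mathbb F_p)$ is perfect and is spanned by logarithms of elements of order $p$. As a $\mathbf G(\mathbb F_p)^+$-module it is completely reducible, without trivial constituents.

A *hypersurface of degree $\le d$* is the zero set in $\mathbf G(\mathbb F_p)$ of a polynomial over $\mathbb F_p$ of degree $\le d$ which does not vanish identically on the variety $\mathbf G_{\mathbb F_p}$. Translates of such hypersurfaces are again of this kind.

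**Lemma 2.1.** *There is $d=d(\mathbf G)$ such that every subgroup $H<\mathbf G(\mathbb F_p)$ not containing $\mathbf G(\mathbb F_p)^+$ lies in a hypersurface of degree $\le d$.*

*Proof.* Let $\mathfrak h$ be the span of the logarithms of the elements of order $p$ in $H$. By Nori's theorem [No, Theorem B], these elements generate $\mathbf H(\mathbb F_p)^+$, where $\mathbf H$ is the algebraic group generated by the corresponding one-parameter subgroups. Hence $\mathfrak h\ne\mathfrak g(\mathbb F_p)$.

The group $H$ preserves $\mathfrak h$. If $\mathbf G_{\mathbb F_p}$ does not, a matrix coefficient of $\operatorname{Ad}$ gives the hypersurface.

Otherwise $\mathfrak h$ is an ideal, and the image of $H$ in $\mathrm{GL}(\mathfrak g(\mathbb F_p)/\mathfrak h)$ has order prime to $p$. By Jordan's theorem this image has an abelian subgroup of bounded index. The image of $\mathbf G(\mathbb F_p)$ is non-abelian, so it is not contained in the linear span of that subgroup. A matrix coefficient therefore vanishes on a subgroup of bounded index in $H$ but not on $\mathbf G(\mathbb F_p)$. Multiply its translates. ∎

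Fix $m\ge1$, and let $\mathsf G$ and $\mathsf G^+$ be the images of $K_p$ and $K_p^+$ modulo $p^m$.

**Lemma 2.2.** *Let $\mathsf A\subset\mathsf G$ be symmetric with $1\in\mathsf A$. If its image modulo $p$ contains $\mathbf G(\mathbb F_p)^+$, then $\mathsf A^{O_m(1)}\supset\mathsf G^+$.*

*Proof.* First let $m=2$, and identify the kernel of reduction modulo $p$ with $\mathfrak g(\mathbb F_p)$. Suppose that a proper $\mathbf G(\mathbb F_p)^+$-submodule $\mathfrak a$ lies in a bounded power of $\mathsf A$. We find a larger submodule with this property. The claim then follows by starting from $\mathfrak a=0$.

Choose $u$ of order $p$ with $\log u\notin\mathfrak a$. For $p\ge2N$, the binomial theorem shows that every lift $\tilde u$ satisfies $\tilde u^p\equiv1+p\log u\pmod{p^2}$. Choose lifts $s_i\in\mathsf A$ of $u^i$ for $i\in\mathbb Z/p\mathbb Z$, with $s_0=1$. Since $s_1^p\notin\mathfrak a$, some $s_is_1s_{i+1}^{-1}$ is an element $Y\in\mathfrak g(\mathbb F_p)\setminus\mathfrak a$.

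Some $u'$ of order $p$ moves $Y$ modulo $\mathfrak a$. Put $R=\operatorname{Ad}(u')-1$. After replacing $Y$ by a suitable $R^jY$ with $j\le\dim\mathfrak g$, we have $RY\notin\mathfrak a$ and $R^2Y\in\mathfrak a$. Then $(u')^t.Y-Y\equiv tRY\pmod{\mathfrak a}$ for all $t$. So $\mathfrak a+\mathbb F_pRY$ lies in a bounded power of $\mathsf A$. The submodule it generates is a sum of at most $\dim\mathfrak g$ of its conjugates.

The deeper congruence layers are now obtained from commutators, because each element of $\mathfrak g(\mathbb F_p)$ is a sum of $\dim\mathfrak g$ brackets. ∎

By Lemma 2.2, $\mathsf G^+$ is perfect and generated by $p$-elements. A finite complex linear group of degree less than $(p-1)/2$ has a normal Sylow $p$-subgroup [FT]. Hence every representation of $\mathsf G$ which is non-trivial on $\mathsf G^+$ has dimension at least $(p-1)/2$.

**Proposition 2.3.** *For $m\ge1$ and $\sigma>0$ there is $b$ such that the following holds for large $p$. Let $\xi_1,\dots,\xi_b$ be independent random elements of $\mathsf G$. Suppose each of them reduces into any given hypersurface of degree $\le d$ with probability at most $p^{-\sigma}$. Then for $\psi:\mathsf G\to\mathbb C$ with $|\psi|\le1$,*
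$$|\mathbb E\,(\psi-\psi^+)(\xi_b\cdots\xi_1)|\le p^{-1},$$
*where $\psi^+$ is the average of $\psi$ over cosets of $\mathsf G^+$.*

*Proof.* Let $\nu$ be the law of one $\xi_i$. Put $\nu_0=\check\nu*\nu$ and $\nu_{j+1}=\nu_j*\nu_j$. These measures are symmetric and satisfy the same bound on hypersurfaces. We claim that for sufficiently small $\eta=\eta(\mathbf G,m,\sigma)>0$,
$$\|\nu_{j+1}\|_2\ge p^{-\eta}\|\nu_j\|_2\quad\Longrightarrow\quad\|\nu_j\|_2^2\le p^{1/2}|\mathsf G|^{-1}.\tag{2.1}$$

Assume the left-hand side. The weighted Balog–Szemerédi–Gowers lemma [Ta, Lemma 1.4.1] gives a $p^{O(\eta)}$-approximate subgroup $\mathsf A$ with $|\mathsf A|\le p^{O(\eta)}\|\nu_j\|_2^{-2}$, a translate of which has $\nu_j$-mass at least $p^{-O(\eta)}$. Let $\bar{\mathsf A}$ be its image modulo $p$.

We use the theorem of Gill, Helfgott, Pyber and Szabó [GH, Theorem 2]. For a symmetric set $S\ni1$ in $\mathrm{GL}_N(\mathbb F_p)$ with $|S^3|<C|S|$, it gives normal subgroups $H_1\le H_2$ of $\langle S\rangle$ such that
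$$H_2/H_1\text{ is nilpotent},\qquad H_1\subset S^{O_N(1)},\qquad |S^{O_N(1)}\cap H_2|\ge C^{-O_N(1)}|S|.$$
For $S=\bar{\mathsf A}$ it follows that $p^{O(\eta)}$ cosets of $H_2$ cover $\bar{\mathsf A}$. One coset of $H_2$ thus has mass at least $p^{-O(\eta)}>p^{-\sigma}$. By Lemma 2.1, $H_2$ contains $\mathbf G(\mathbb F_p)^+$. As this group is perfect, so does $H_1$. Lemma 2.2 now gives $|\mathsf A|\ge p^{-O(\eta)}|\mathsf G|$, which proves (2.1).

Since $|\mathsf G|\le p^{O(1)}$, the conclusion of (2.1) holds for some bounded $j$. Let $\pi$ be irreducible and non-trivial on $\mathsf G^+$. By Plancherel's formula,
$$\|\pi(\nu)\|^{2^{j+2}}=\|\pi(\nu_j)\|^2\le p^{1/2}/\dim\pi\le3p^{-1/2}.$$
So $\|\pi(\nu)\|\le p^{-\eta'}$ for a fixed $\eta'>0$. The expectation in the statement is then at most $|\mathsf G|^{1/2}p^{-\eta'b}$, and we choose $b$ large. ∎

## 3. Growth of heights

Throughout §§3–5 we are in the setting of Theorem 1.5 and **assume that (O) fails**. We write $\ell=\log P$ and fix $K$ as in §1.5 with $f$ invariant under $K$. The value of $A$ is fixed in §4.1.

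For a rational subspace $W$ with Plücker vector $w$, define $\lambda_p(W)$ by
$$\|a_pg_p.w\|_p=P^{\lambda_p(W)}\|g_p.w\|_p.$$
Then $\lambda_p(W)=O(1)$ and
$$H(a_Ig,W)=H(g,W)\,P^{\sum_{p\in I}\lambda_p(W)}.\tag{3.1}$$

Suppose that $W$ is not an ideal and that $H(a_Eg,W)\le P^k$ for some $E$ with $|E|\le k$. Then $H(g,W)\le P^{O(k)}\le\exp(\ell^{A+2})$. As (O) fails, $\sum_{p\in\mathcal P}\lambda_p(W)\ge\beta|\mathcal P|-O(k)$. Using $e^{-s}\le1-s+s^2$ for small $|s|$, we find $t,c\in(0,1)$, depending only on $\mathbf G$ and $\beta$, such that
$$\mathop{\mathbb E}_{p\in\mathcal P\setminus E'}e^{-t\lambda_p(W)}\le e^{-c}\qquad\text{for every }E'\text{ with }|E'|\le2k.\tag{3.2}$$

**Lemma 3.1** (Non-divergence). *Let $I\subset\mathcal P$ be a random subset of a given cardinality at most $k$. Then $\Pr(\operatorname{ht}(a_Ix)\ge P^u)\ll e^{-tu}$ for every $u$.*

*Proof.* Let $d_0=\dim\mathfrak g$ and $\alpha_i(h\Gamma)=\max_{\dim W=i}H(h,W)^{-t/\ell}$. Let $y=a_Ex$ with $|E|<k$, and let $W_i$ attain the maximum for $h=a_Eg$.

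By (1.1), every other $W$ of dimension $i$ satisfies $H(h,W)^{-t/\ell}\le\sqrt{\alpha_{i-j}(y)\alpha_{i+j}(y)}$ for some $j\ge1$. Applying $a_p$ changes each such quantity by a bounded factor. If $H(h,W_i)<1$, then $W_i$ is not an ideal and (3.2) applies to it. In all cases
$$\mathop{\mathbb E}_{p\notin E}\alpha_i(a_py)\le e^{-c}\alpha_i(y)+O\Big(1+\max_{j\ge1}\sqrt{\alpha_{i-j}(y)\alpha_{i+j}(y)}\Big).$$

Put $\alpha=\sum_i\eta^{i(d_0-i)}\alpha_i$ with $0<\eta<1$. Then $\eta^{i(d_0-i)}\sqrt{\alpha_{i-j}\alpha_{i+j}}\le\eta^{j^2}\alpha$. For a small fixed $\eta$ we obtain
$$\mathop{\mathbb E}_{p\notin E}\alpha(a_py)\le e^{-c/2}\alpha(y)+O(1).$$
Since $\alpha(x)\ll1$, choosing the elements of $I$ one at a time gives $\mathbb E\,\alpha(a_Ix)\ll1$. Now apply Markov's inequality. ∎

The next lemma says that two different products rarely make the same subspace small.

**Lemma 3.2** (Separation). *Let $S_0,S_1,S_2\subset\mathcal P$ be random disjoint subsets of given cardinalities, with $|S_1|=|S_2|=m$ and $|S_0|+m\le k$. Let $1\le u\le k$. Consider the event that $\operatorname{ht}(a_{S_0\cup S_1}x)\le P^u$ and that some non-ideal $W$ satisfies*
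$$H(a_{S_0\cup S_1}g,W)\le P^u\qquad\text{and}\qquad H(a_{S_0\cup S_2}g,W)\le P^u.$$
*Its probability is at most $P^{O(u)}e^{-cm/2}$.*

*Proof.* Condition on $S_0$ and $S_1$. By (1.3) there are $P^{O(u)}$ candidates for $W$. For each of them, (3.2) gives $\mathbb E\exp(-t\sum_{p\in S_2}\lambda_p(W))\le e^{-cm}$. So outside an event of probability $P^{O(u)}e^{-cm/2}$, every candidate has $\sum_{p\in S_2}\lambda_p(W)\ge cm/2t$.

If such a candidate satisfies the second inequality, (3.1) gives $\operatorname{ht}(a_{S_0}x)\ge P^{cm/2t-u}$. By Lemma 3.1 this has probability $\ll e^{tu-cm/2}$. ∎

## 4. Comparison with Hecke operators

For a $K$-invariant function $F$ on $X$ and $p\in\mathcal P$, define
$$T_pF(y)=\int_{K_p}F(a_p\kappa y)\,d\kappa.$$
Call $F$ *tame* if it is $K$-invariant, $|F|\le1$, and $|F(hy)-F(y)|\le\eta$ for all $\eta>0$, $h\in\mathcal B_\eta$ and $y\in X$. The operators $T_p$ preserve tameness.

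**Proposition 4.1.** *Let $F$ be tame and $k/2\le m<k$. Let $I\subset\mathcal P$ be a random subset with $m$ elements and let $p\in\mathcal P\setminus I$ be random. Then*
$$\mathbb E\,F(a_pa_Ix)=\mathbb E\,T_pF(a_Ix)+O(P^{-\delta/3}).$$

The proof occupies the rest of this section.

### 4.1. Parameters and blocks

Let $d$ be as in Lemma 2.1, and let $\rho$ be the sum of the tensor powers of order $\le d$ of the standard representation. Let $\mathcal E$ be the $\mathbb Q$-algebra spanned by $\rho(\Gamma)$, and put $r=\dim\mathcal E$. As $\Gamma$ is Zariski dense, the dual of $\mathcal E$ is the space of polynomial functions of degree $\le d$ on $\mathbf G$.

Let $b$ be given by Proposition 2.3 for the exponent $m_0=\lceil N/\delta\rceil$ and $\sigma=\delta/3r$. Set
$$J=rb,\qquad A=2J+3,\qquad n_j=\lceil\ell^{2j+2}\rceil\quad(0\le j\le J),\qquad u_j=\ell^{1/2}n_{j-1}\quad(1\le j\le J).$$

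We generate $(I,p)$ as follows. Choose at random, all disjoint,

- a set $I_*$ of $m-n_1-\dots-n_J$ primes,
- for $1\le j\le J$ a *pool* $\mathcal Q_j$ consisting of $n_j$ ordered pairs of primes, and
- the prime $p$.

A *transversal* of a pool contains one prime from each pair. Let $I_j$ be independent random transversals of the $\mathcal Q_j$, and put $I=I_*\cup I_1\cup\dots\cup I_J$. By symmetry $(I,p)$ has the required law. We apply the blocks in decreasing order:
$$g^{(J)}=a_{I_*}g,\qquad g^{(j-1)}=a_{I_j}g^{(j)},\qquad g^{(0)}=a_Ig.$$

### 4.2. Making the blocks independent

For $0\le j\le J$ let
$$K^{(j)}=\{\kappa\in K: a_q\kappa_qa_q^{-1}\in K_q\text{ for all primes }q\text{ in }\mathcal Q_1,\dots,\mathcal Q_j\}.$$
This group has index $P^{O(n_j)}$ in $K$. For $j\ge1$ and every transversal $S$ of $\mathcal Q_j$ we have $a_SK^{(j)}a_S^{-1}\subset K^{(j-1)}$.

By (1.2) there is a set $\mathcal N_j\subset\mathbf G(\mathbb A)$ with $P^{O(n_j)}$ elements, depending only on the pools, such that
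$$\{y\in X:\operatorname{ht}(y)\le2P^{n_0}\}\subset\mathcal B_{1/P}K^{(j)}\mathcal N_j\Gamma.$$
We can arrange that each $z\in\mathcal N_j$ has $\|z_\infty\|\le P^{O(n_0)}$, has finite part in $K\mathcal R$, and has trivial component at every large prime outside the pools.

For $z\in\mathcal N_j$ and a transversal $S$ of $\mathcal Q_j$ with $\operatorname{ht}(a_Sz\Gamma)\le2P^{n_0}$, fix a decomposition
$$a_Sz\,\gamma(z,S)=\epsilon\,\kappa\,z'(z,S),\tag{4.1}$$
where $\gamma(z,S)\in\Gamma$, $\epsilon\in\mathcal B_{1/P}$, $\kappa\in K^{(j-1)}$ and $z'(z,S)\in\mathcal N_{j-1}$. Reading (4.1) at each place shows that $\gamma(z,S)$ has size $P^{O(n_j)}$, and that for $q\in\mathcal P$,
$$\gamma(z,S)\in K_qa_q^{-1}K_q\ \text{ if }q\in S,\qquad\gamma(z,S)\in K_q\ \text{ if }q\notin S.\tag{4.2}$$

Call a non-empty set $C$ of such transversals *spread* if every proper subspace of
$$U(C)=\operatorname{span}\{\rho(\gamma(z,S)):S\in C\}$$
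contains $\rho(\gamma(z,S))$ for at most $|C|/P$ elements $S\in C$. Every non-empty set has a spread subset of relative size at least $P^{1-r}$: pass repeatedly to a subspace violating the condition.

Given $z$, we first sort the transversals by the value of $z'(z,S)$. From each class we remove spread subsets as above, until less than a proportion $1/P$ of the class is left. The removed sets are called *cells*. Each class yields at most $P^r$ cells. So there are at most $|\mathcal N_{j-1}|P^r\le P^{u_j}$ cells for given $z$.

We now follow the random product. If $\operatorname{ht}(g^{(J)}\Gamma)\le P^{n_0}$, choose $\gamma_*\in\Gamma$ and $z_J\in\mathcal N_J$ with $g^{(J)}\gamma_*\in\mathcal B_{1/P}Kz_J$ and with the $K$-factor in $K^{(J)}$. Given $z_j$, let $C_j$ be the cell containing $I_j$, and put
$$\gamma_j=\gamma(z_j,I_j),\qquad z_{j-1}=z'(z_j,I_j).$$
Since $\mathbf G(\mathbb R)$ commutes with every $a_q$, induction and (4.1) give
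$$g^{(j)}\gamma_*\gamma_J\cdots\gamma_{j+1}\in\mathcal B_{(J+1-j)/P}\,K^{(j)}z_j.\tag{4.3}$$
In particular $\operatorname{ht}(a_{I_j}z_j\Gamma)\le2\operatorname{ht}(g^{(j-1)}\Gamma)$. So the construction can break down only if some $g^{(j)}\Gamma$ has height above $P^{n_0}$, or some $I_j$ lies in a discarded remainder. By Lemma 3.1 this has probability $O(1/P)$.

By the *history* we mean the pools, the set $I_*$ and the cells $C_J,\dots,C_1$. The pools and $I_*$ determine $z_J$, while $z_j$ and $C_j$ determine $z_{j-1}$. Hence, given the pools and $I_*$, a history occurs precisely when $I_j\in C_j$ for all $j$. We have shown:

> Conditionally on the history, the $z_j$ are fixed, the $I_j$ are independent and uniform in $C_j$, and $p$ is independent of them and uniform among the unused primes. In particular, $\gamma_1,\dots,\gamma_J$ are independent.

### 4.3. The cells escape from subgroups

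Call $C_j$ *bad* if there is a subspace $0\ne U\subsetneq\mathcal E$, spanned by elements $\rho(\xi)$ with $\xi\in\Gamma$ of size at most $P^{u_j}$, such that $\rho(\gamma(z_j,S))U$ is the same for all $S\in C_j$.

**Lemma 4.2.** *The probability that $C_j$ is defined and bad is $O(1/P)$.*

*Proof.* Cells with fewer than $2^{n_j}P^{-u_j-1}$ elements carry total probability at most $1/P$. Call the other cells large, and suppose that $C_j$ is large and bad. Write $\gamma_S=\gamma(z_j,S)$.

Let $\mathbf L$ be the stabilizer of $U$ under left multiplication by $\rho(\mathbf G)$. It is a proper subgroup, because $U$ contains an invertible element and $U\ne\mathcal E$. Its Lie algebra $\mathfrak l$ is cut out by linear equations, and Cramer's rule gives $H(1,\mathfrak l)\le P^{O(u_j)}$. We have $\gamma_S^{-1}\gamma_{S'}\in\mathbf L(\mathbb Q)$ for all $S,S'\in C_j$.

We claim that $\mathfrak l$ is not an ideal. Otherwise $\mathbf L^\circ$ acts trivially on some $\mathfrak g_i$. Then $\mathbf L(\mathbb Q)$ has finite image in $\mathrm{GL}(\mathfrak g_i)$, of bounded order by Minkowski's theorem. By (4.2) and admissibility, the action of $\gamma_S$ on $\mathfrak g_i$ determines $S$. Thus $|C_j|=O(1)$, which contradicts largeness.

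The subspace $W=\gamma_*\gamma_J\cdots\gamma_{j+1}\gamma_S.\mathfrak l$ does not depend on $S\in C_j$, and it is not an ideal. Applying (4.3) with $I_j$ replaced by $S$, we get
$$H(a_Sg^{(j)},W)\le P^{O(u_j)}\quad\text{and}\quad\operatorname{ht}(a_Sg^{(j)}\Gamma)\le P^{O(u_j)}\qquad\text{for all }S\in C_j.\tag{4.4}$$

Let $I_j'$ be another independent random transversal of $\mathcal Q_j$. Then
$$\Pr(C_j\text{ large and bad})\le P^{u_j+1}\Pr(C_j\text{ large and bad, and }I_j'\in C_j).$$
By (4.4), the last event implies the event of Lemma 3.2, with $u=O(u_j)$ and
$$S_0=I_*\cup I_J\cup\dots\cup I_{j+1}\cup(I_j\cap I_j'),\qquad S_1=I_j\setminus I_j',\qquad S_2=I_j'\setminus I_j.$$
Given their cardinalities, these are uniformly random disjoint subsets of $\mathcal P$. Moreover $|S_1|=|S_2|\ge n_j/4$, except with probability $e^{-n_j/8}$. Therefore
$$\Pr(C_j\text{ large and bad})\le P^{O(u_j)}e^{-cn_j/8}.$$
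This is at most $1/P$, since $u_j\log P\ll n_j\ell^{-1/2}$. ∎

Fix from now on a history in which no cell is bad. Group the $\gamma_j$ into the $b$ independent products
$$\xi_i=\gamma_{ir}\gamma_{ir-1}\cdots\gamma_{(i-1)r+1}\qquad(1\le i\le b).$$

**Lemma 4.3.** *For every non-zero linear form $\varphi$ on $\mathcal E$ we have $\Pr(\varphi(\rho(\xi_i))=0)\le r/P$.*

*Proof.* Put $j_0=(i-1)r$ and $V_0=\mathbb Q\cdot1$. For $1\le s\le r$ let $V_s$ be the span of $U(C_{j_0+s})V_{s-1}$. The space $V_{s-1}$ is spanned by images of elements of $\Gamma$ of size $P^{O(n_{j_0+s-1})}\le P^{u_{j_0+s}}$. As $C_{j_0+s}$ is not bad, either $V_{s-1}=\mathcal E$ or $\dim V_s>\dim V_{s-1}$. Hence $V_r=\mathcal E$.

So $(y_r,\dots,y_1)\mapsto\varphi(y_r\cdots y_1)$ is a non-zero multilinear form on $\prod_sU(C_{j_0+s})$. Substitute the independent elements $\rho(\gamma_{j_0+s})$ one at a time. Since the cells are spread, each substitution makes the form vanish identically with probability at most $1/P$. ∎

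### 4.4. Reduction modulo the last prime

Choose monomials $\varphi_1,\dots,\varphi_r$ forming a basis of the polynomial functions of degree $\le d$ on $\mathbf G$. For large $p$ their reductions span the corresponding space over $\mathbb F_p$. Take independent copies $\xi^{(1)},\dots,\xi^{(r)}$ of $\xi_i$ and put
$$\Delta=\det\big(\varphi_s(\xi^{(s')})\big)_{s,s'}.$$
By Lemma 4.3, $\Pr(\Delta=0)\le r^2/P$. By (4.2), $\Delta$ is integral at every unused prime of $\mathcal P$. Its numerator is at most $P^{O(n_J)}$, so a non-zero $\Delta$ is divisible by $O(n_J)$ of these primes.

The average of $\Pr(p\mid\Delta)$ over the unused primes is therefore at most $r^2/P+O(n_J/|\mathcal P|)\le P^{-2\delta/3}$. Outside a proportion $O(P^{-\delta/3})$ of the primes $p$, we thus have $\Pr(p\mid\Delta)\le P^{-\delta/3}$ for all $i$.

Fix such a prime. If all $\xi^{(s')}$ reduce into one hypersurface of degree $\le d$, then $p\mid\Delta$. So each $\xi_i$ reduces into a given hypersurface with probability at most $P^{-\delta/3r}\le p^{-\sigma}$, and Proposition 2.3 applies.

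By (4.3) with $j=J$, the element $\kappa_0=g_p\gamma_*$ lies in $K_p$. By (4.3) with $j=0$, we have $a_Ix=\epsilon\kappa z_0\Gamma$ with $\epsilon\in\mathcal B_{(J+1)/P}$, $\kappa\in K$ and $\kappa_p=\kappa_0\xi_b\cdots\xi_1$. Define $\psi$ on $K_p$ by $\psi(\xi)=F(a_p\kappa_0\xi z_0\Gamma)$, with $\kappa_0\xi$ placed at $p$. Tameness gives
$$F(a_pa_Ix)=\psi(\xi_b\cdots\xi_1)+O(1/P),\qquad T_pF(a_Ix)=T_pF(z_0\Gamma)+O(1/P).$$

The function $\psi$ is left invariant under a $K_p$-conjugate of $K_p\cap a_p^{-1}K_pa_p$. This group contains the principal congruence subgroup of level $p^{m_0}$, since $\|a_p\|_p\|a_p^{-1}\|_p\le P^N$. By the Cartan decomposition, it also contains the integral points of the centralizer of a maximal split torus. Hence it maps onto $K_p/K_p^+$. It follows that $\psi^+$ is the constant $\int_{K_p}\psi=T_pF(z_0\Gamma)$. Proposition 2.3 gives
$$\mathbb E\,\psi(\xi_b\cdots\xi_1)=T_pF(z_0\Gamma)+O(P^{-\delta}).$$
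Averaging over $p$ and over the history proves Proposition 4.1. ∎

## 5. Proof of Theorem 1.5

We need property $(\tau)$ in the following weak form; see [Cl], [COU] and [GMO, §3]. Let $\mathbf G'$ be simply connected and absolutely almost simple over a number field $E$, and let $v$ be a place of large residue characteristic. Let $\varphi\in L^2(\mathbf G'(\mathbb A_E)/\mathbf G'(E))$ have mean zero and be invariant under $\mathbf G'(\mathcal O_v)$. Then
$$|\langle h\varphi,\varphi\rangle|\le\tfrac14\|\varphi\|_2^2\qquad\text{for }h\in\mathbf G'(E_v)\setminus\mathbf G'(\mathcal O_v).\tag{5.1}$$

**Lemma 5.1.** *Let $F\in L^2(X)$ be $K$-invariant and orthogonal to the $\mathbf G(\mathbb A)^+$-invariant functions. Then $\|T_pF\|_2^2\le\frac34\|F\|_2^2$ for $p\in\mathcal P$.*

*Proof.* Let $\tilde{\mathbf G}_i$ be the $\mathbb Q$-simple factors of the simply connected cover. Their adelic images are normal in $\mathbf G(\mathbb A)$. Decomposing orthogonally into $\mathbf G(\mathbb A)$-invariant pieces, we may assume that $F$ has mean zero on almost every orbit of one group $\tilde{\mathbf G}_i(\mathbb A)$.

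Write $\tilde{\mathbf G}_i=\operatorname{Res}_{E/\mathbb Q}\mathbf G'$. By admissibility there is $v\mid p$ such that $a_p$ does not normalize $K'=\mathbf G'(\mathcal O_v)$. Averaging over $K'$ instead of $K_p$ can only increase the norm, so
$$\|T_pF\|_2^2\le\int_{K'}|\langle a_p\kappa a_p^{-1}F,F\rangle|\,d\kappa.$$
The $\kappa$ with $a_p\kappa a_p^{-1}\in K'$ form a proper subgroup of $K'$. For all other $\kappa$ we apply (5.1) on each $\tilde{\mathbf G}_i(\mathbb A)$-orbit, parametrized from a representative whose $p$-component lies in $K_p$. The integral is at most $(\frac12+\frac14)\|F\|_2^2$. ∎

The function $\bar f$ is bounded and invariant under $K\mathbf G(\mathbb A)^+$. So a fixed positive multiple $F_0$ of $f-\bar f$ is tame. Let $p_1,\dots,p_k$ be a random sequence of distinct primes in $\mathcal P$. Put $s=\lceil\ell^3\rceil$ and $F_i=T_{p_i}F_{i-1}$.

Conditioning on $p_1,\dots,p_i$ changes the law of the remaining primes by $O(k^2/|\mathcal P|)$ in total variation. Applying Proposition 4.1 to $F_0,\dots,F_{s-1}$ therefore gives
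$$\mathbb E\,F_0(a_{p_1}\cdots a_{p_k}x)=\mathbb E\,F_s(y)+O(sP^{-\delta/3}),\qquad y=a_{p_{s+1}}\cdots a_{p_k}x.$$

By Lemma 5.1, $\|F_s\|_2^2\le(3/4)^s$. If $|F_s(y)|=\eta$, then $|F_s|\ge\eta/2$ on $\mathcal B_{\eta/2}Ky$. By (1.2) this set has measure $\gg(\eta/\operatorname{ht}(y))^{O(1)}$. Hence
$$|F_s(y)|^{O(1)}\ll\operatorname{ht}(y)^{O(1)}(3/4)^s.$$
By Lemma 3.1, $\operatorname{ht}(y)\le\exp(\ell^{5/2})$ except with probability $O(1/P)$. Thus $\mathbb E\,F_s(y)=O(1/P)$, and (E) follows for large $P$. ∎

# Part 2. From products to measures and quadratic forms

## 6. Invariant measures

Let the notation be as in Theorem 1.6, and suppose that $\mu$ is not invariant under $\mathbf G(\mathbb A)^+$. Theorem 1.5 will give approximate rational obstructions at all large scales. Recurrence will then show that one of them is exact.

### 6.1. Subalgebras containing a regular element

Let $\mathfrak m\subset\mathfrak g$ be a rational subalgebra containing a regular semisimple element $Y$ of $\mathfrak g$, with centralizer $\mathfrak z$. Then $\mathfrak m=(\mathfrak m\cap\mathfrak z)\oplus[Y,\mathfrak m]$, and $\mathfrak m\cap\mathfrak z$ is a Cartan subalgebra of $\mathfrak m$. So $e(\mathfrak m)=\dim[Y,\mathfrak m]$ does not depend on $Y$. Decomposing the normalizer in the same way gives
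$$\mathfrak n(\mathfrak m)=[Y,\mathfrak m]\oplus\{Z\in\mathfrak z:[Z,[Y,\mathfrak m]]\subset[Y,\mathfrak m]\}.\tag{6.1}$$
Thus $\mathfrak n(\mathfrak m)$ is self-normalizing and has the same value of $e$. It is proper if $\mathfrak m$ is, since $[Y,\mathfrak g]$ generates $\mathfrak g$.

Let $\mathcal L_e$ be the set of proper self-normalizing rational subalgebras $\mathfrak l$ which contain a regular semisimple element and have $e(\mathfrak l)=e$. By (6.1):

**(∗)** If $\mathfrak l\ne\mathfrak l'$ lie in $\mathcal L_e$ and $\mathfrak l\cap\mathfrak l'$ contains a regular semisimple element, then $\mathfrak n(\mathfrak l\cap\mathfrak l')\in\mathcal L_{e'}$ for some $e'<e$.

Write $H(W)=H(1,W)$. The reduction of $W$ modulo $p$ means that of its saturated lattice. Suppose $W,W'$ have height at most $T\ge2$. Then $W\cap W'$ and $\mathfrak n(W)$ have height $T^{O(1)}$, and forming them commutes with reduction modulo all but $O(\log T)$ primes. Indeed, they are kernels of integer matrices with entries $T^{O(1)}$, and only primes dividing a non-zero minor need to be excluded.

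### 6.2. Approximate obstructions

Choose $c_0\ge1$ such that $\|a_p^{\pm1}\|_p\le p^{c_0}$ for large $p$. We may assume $\theta\le1$. Put
$$\delta=\theta/2c_0,\qquad\ell_i=2^i,\qquad P_i=e^{\ell_i},\qquad\mathcal P_i=\mathcal P\cap[P_i^\delta,P_i^{1/c_0}].$$
For large $i$ and any choice of signs, the family $(a_p^{\pm1})_{p\in\mathcal P_i}$ is $(P_i,\delta)$-admissible.

There is $f\in C_c^\infty(X)$ with $\int(f-\bar f)\,d\mu\ne0$, since otherwise $\mu$ would be $\mathbf G(\mathbb A)^+$-invariant. Fix a compact set $\Omega\subset X$ of measure close enough to $1$. By $\Lambda$-invariance, for all large $i$ and all signs, (E) fails on a subset of $\Omega$ of measure bounded below. Choose representatives $g(y)$ of the points $y\in\Omega$ measurably, inside a compact subset of $\mathbf G(\mathbb A)$.

For large $p\in\mathcal P$ let
$$Y_p(y)=g(y)_p^{-1}.d\chi_p(1)\in\mathfrak g(\mathbb Z_p).$$
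Say that a rational subspace *catches $p$ at $y$* if its reduction modulo $p$ contains that of $Y_p(y)$. The roots take bounded non-zero integer values on $d\chi_p(1)$. So a subspace which catches one large prime contains a regular semisimple element.

Let $Z(e,B,i)$ be the set of $y\in\Omega$ for which some $\mathfrak l\in\mathcal L_e$ with $\log H(\mathfrak l)\le\ell_i^B$ catches all but $3^{-e-1}|\mathcal P_i|$ primes of $\mathcal P_i$ at $y$.

**Lemma 6.1.** *For some $B$, the measure of $\bigcup_eZ(e,B,i)$ is bounded below for large $i$.*

*Proof.* Apply Theorem 1.5 with $\beta=\delta\,3^{-\dim\mathbf G}/6$ and independent random signs. Let $\lambda_p^\pm(W)$ be defined as in §3, for $a_p^{\pm1}$, $g(y)$ and $P_i$.

For fixed $y$ there are $\exp(O(\ell_i^{A+2}))$ candidates for $W$ in (O). By Hoeffding's inequality, with probability $1-o(1)$, all of them have the following property: the sum of the $\lambda_p^\pm(W)$ with the chosen signs is within $\beta|\mathcal P_i|$ of its mean. By Fubini, on a subset of $\Omega$ of measure bounded below there is a non-ideal $W$ with
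$$\log H(W)\ll\ell_i^{A+2},\qquad\sum_{p\in\mathcal P_i}\big(\lambda_p^+(W)+\lambda_p^-(W)\big)\le5\beta|\mathcal P_i|.$$

Let $w$ be a primitive Plücker vector of $W$, and decompose the unit vector $g(y)_p.w$ into weight vectors of $\chi_p$. This decomposition is defined over $\mathbb Z_p$, and some component is a unit vector. Hence $\lambda_p^++\lambda_p^-\ge0$. If two components are unit vectors, then $\lambda_p^++\lambda_p^-\ge\log p/\ell_i\ge\delta$. If only one is, then $Y_p(y)$ normalizes $W$ modulo $p$.

So the proper subalgebra $\mathfrak n(W)$ catches all but $(5\beta/\delta+o(1))|\mathcal P_i|$ primes of $\mathcal P_i$. Take $\mathfrak l=\mathfrak n(\mathfrak n(W))$. ∎

### 6.3. Proof of Theorem 1.6

Let $e$ be minimal such that, for some integer $B\ge1$, we have $\mu(Z(e,B,i))\ge\ell_i^{-B}$ for infinitely many $i$. It exists by Lemma 6.1. By minimality, the sets $R_i=\bigcup_{e'<e}Z(e',2B+4,i)$ satisfy $\mu(R_i)\ll\ell_i^{-B-1}$.

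Fix a large $i_0$ with $\mu(Z(e,B,i_0))\ge\ell_{i_0}^{-B}$. On this set choose a measurable witness $\mathfrak l(y)\in\mathcal L_e$, with primitive Plücker vector $w(y)$. For $i\ge i_0$ let $Z_i$ consist of those $y\in Z(e,B,i_0)$ at which $\mathfrak l(y)$ catches all but $3^{-e-1}|\mathcal P_j|$ primes of $\mathcal P_j$, for every $j$ with $i_0\le j\le i$. Put $m_i=\ell_i^{B+1}$. Implied constants below do not depend on $i_0$.

**Claim.** *Let $p\in\mathcal P$ with $p\le P_{i+1}$, and let $|n|\le m_i^2$. If $y\in Z_i\setminus R_i$ and $y'=a_p^ny\in Z_i$, then*
$$\|a_p^ng(y)_p.w(y)\|_p\ll\exp(\ell_i^B).$$

To see this, write $a_p^ng(y)\gamma=g(y')$ with $\gamma\in\Gamma$, and put $\mathfrak l'=\gamma.\mathfrak l(y')$. Then $\log H(\mathfrak l')\ll\ell_i^{2B+3}$. For $q\in\mathcal P_i\setminus\{p\}$ we have $\gamma\in K_q$ and $Y_q(y')=\gamma^{-1}.Y_q(y)$. So $\mathfrak l'$ catches $q$ at $y$ if $\mathfrak l(y')$ catches $q$ at $y'$.

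Hence $\mathfrak l(y)\cap\mathfrak l'$ catches all but $(2\cdot3^{-e-1}+o(1))|\mathcal P_i|\le3^{-e}|\mathcal P_i|$ primes of $\mathcal P_i$ at $y$, and it catches at least one. If $\mathfrak l'\ne\mathfrak l(y)$, then (∗) shows that $y\in R_i$, which is excluded. Thus $\mathfrak l'=\mathfrak l(y)$, and
$$H(a_p^ng(y),\mathfrak l(y))=H(g(y'),\mathfrak l(y'))\ll\exp(\ell_i^B).$$
As $H(g(y),\mathfrak l(y))\gg1$, the claim follows.

For any measure-preserving transformation, the points of $Z_i$ which do not return to $Z_i$ within $m_i$ steps have measure at most $1/m_i$. Apply this to $a_p^{m_i}$ and $a_p^{-m_i}$, and use the claim. For each $p\le P_{i+1}$ in $\mathcal P$, and all $y\in Z_i$ outside a set of measure $O(\ell_i^{-B-1})$, we find:
$$\text{every component of non-zero weight of }g(y)_p.w(y)\text{ has norm}\ll\exp(\ell_i^B)\,p^{-m_i}.\tag{6.2}$$

Let $p\in\mathcal P_{i+1}$. Then (6.2) implies that $Y_p(y)$ normalizes $\mathfrak l(y)$ modulo $p$. Since $\mathfrak l(y)$ is self-normalizing, it catches $p$, unless $p$ is one of $O(\ell_i^B)$ exceptional primes depending on $y$. Markov's inequality gives $\mu(Z_i\setminus Z_{i+1})\ll\ell_i^{-B-1}$. These bounds sum to $O(\ell_{i_0}^{-B-1})$. So $Z=\bigcap_iZ_i$ has positive measure if $i_0$ is large.

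Now fix any $p\in\mathcal P$ and let $i\to\infty$ in (6.2). For almost every $y\in Z$, the element $a_p$ fixes $g(y)_p.w(y)$. With $g=g(y)$ and $\mathbf L=\operatorname{Stab}_{\mathbf G}(w(y))\ne\mathbf G$, we get $g^{-1}\Lambda g\subset\mathbf L(\mathbb A)$. The set $g\mathbf L(\mathbb A)\Gamma$ is closed, because $\Gamma.w(y)$ is discrete in the adelic vector space.

The points with this property form a $\Lambda$-invariant set of positive, hence full, measure. Almost every orbit is dense in the support of $\mu$, and the theorem follows. ∎

### 6.4. Proof of Corollary 1.7

We may assume that the measure is ergodic. Suppose it is not the Haar measure. Choose $g\Gamma$ and $\mathbf L$ as in Theorem 1.6, with $g\Gamma$ recurrent under both $a_2$ and $a_2^{-1}$. Each $b_p=g_p^{-1}a_pg_p$ generates a Zariski dense subgroup of a torus, so $b_p\in\mathbf L^\circ(\mathbb Q_p)$.

Suppose $\mathbf L^\circ$ preserves a proper non-zero rational subspace of $\mathbb Q^n$. Then $b_2$ multiplies its Plücker vector by a non-trivial power of $2$. Its covolume at $a_2^jg\Gamma$ tends to zero as $j\to\infty$ or as $j\to-\infty$, contradicting recurrence.

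So the commutant of $\mathbf L^\circ$ in $\mathrm{Mat}_n(\mathbb Q)$ is a division algebra. Over each $\mathbb Q_p$ it embeds into the commutant $\mathbb Q_p^n$ of $b_p$. It is therefore a number field in which every prime splits completely, that is, $\mathbb Q$. Thus $\mathbf L^\circ$ is absolutely irreducible.

The differences $e_i-e_j$ are distinct. So in an eigenbasis of $b_2$, the Lie algebra of $\mathbf L$ is spanned by diagonal and elementary matrices. Irreducibility and the relations $[E_{ij},E_{jl}]=E_{il}$ for $i\ne l$ force all $E_{ij}$ to occur. Hence $\mathbf L=\mathrm{SL}_n$, a contradiction. ∎

## 7. Representations in codimension one

Let $V=\mathbb Q^n$, $M_0=\mathbb Z^n$ and $\mathbf G=\mathrm{SO}_Q$, so that $X$ is compact. The lattices in the genus of $M_0$ are the $g_f^{-1}M_0$ with $g\in\mathbf G(\mathbb A)$. For such a lattice $M$, let $H_M(W)$ be the covolume of $W\cap\operatorname{End}(M)$ for a fixed $\mathrm O_Q(\mathbb R)$-invariant Euclidean structure on $\mathfrak g(\mathbb R)$. Then $H(g,W)\asymp H_M(W)$ for $M=g_f^{-1}M_0$. Let $s_v$ be the reflection along an anisotropic vector $v$.

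### 7.1. Obstructions give short vectors

**Lemma 7.1.** *Let $M$ be in the genus, let $0\ne v\in V$, and let $W\subset\mathfrak g$ be a rational subspace which is not an ideal. Suppose that $W$ and $W'=s_vWs_v$ have $H_M$-height at most $T\ge2$. Then $M\cap v^\perp$ contains a vector $y\ne0$ with $Q(y)\ll T^{O(1)}$.*

*Proof.* There are finitely many classes in the genus, so we may use a basis of $M$ with bounded Gram matrix. Consider the affine scheme
$$Z=\{u:Q(u)^2\,s_uYs_u\in W'\text{ for all }Y\in W\}.$$
It is defined by boundedly many quartic equations with integer coefficients $\ll T^{O(1)}$, and $v\in Z$.

Write $v\wedge y=\langle\cdot,v\rangle_Q\,y-\langle\cdot,y\rangle_Q\,v\in\mathfrak g$. For $y\perp v$, the derivative of $s_vs_{v+\tau y}$ at $\tau=0$ is $-2\,v\wedge y/Q(v)$. So the tangent space of $Z$ at $v$ is the rational subspace
$$V_1=\{y:v\wedge y\in\mathfrak n(W)\}\ni v.$$
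The elements $v\wedge y$ with $y\in V_1$ generate $\mathfrak{so}(V_1)$. Hence $\mathrm{SO}(V_1)$ preserves $W$. In particular $V_1\ne V$.

For $0\ne u\in V_1$ we have $s_vs_u\in\mathrm{SO}(V_1)$, so $s_uWs_u=W'$. Thus $V_1\subset Z$. Being also the tangent space at $v$, it is an irreducible component of $Z$.

By the arithmetic Bézout inequality [KPS, §2.2], the irreducible components of a variety defined by boundedly many equations of bounded degree, with coefficients $\ll T^{O(1)}$, have logarithmic height $O(\log T)$. So $V_1$ has height $\ll T^{O(1)}$, and so does $V_1^\perp\ne0$. Minkowski's theorem gives the required vector in $M\cap V_1^\perp\subset M\cap v^\perp$. ∎

### 7.2. The lattices containing a representation

By hypothesis there is a lattice $M_q\subset V$ with $Q|_{M_q}\simeq q$ which is contained in a lattice of the proper spinor genus of $M_0$. Let $\mathcal M$ be the set of all lattices of the genus containing $M_q$. As $D$ is square-free, $M_q$ is primitive in each of them. Let $s$ be the reflection fixing $M_q$ pointwise.

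The set $\mathcal M$ is a product of local sets. For $M\in\mathcal M$ let $v$ generate $M\cap M_q^\perp$. By [AMW, Proposition 5.1], $Q(v)/D$ is a quotient of two divisors of $\operatorname{disc}(Q)$. Moreover $M$ lies between $M_q\oplus\mathbb Zv$ and its dual. We obtain the following local description.

- If $p\mid2\operatorname{disc}(Q)$, there are $O(1)$ possibilities for $M_p$.
- If $p\nmid2D\operatorname{disc}(Q)$, there is only one.
- If $p\mid D$ and $p\nmid2\operatorname{disc}(Q)$, then $M_p$ corresponds to an isotropic line in a non-degenerate plane over $\mathbb F_p$. Since $p$ divides $Q(v)$ exactly once, $sM_p\ne M_p$. The two possibilities are $M_p$ and $sM_p$.

Hence $|\mathcal M|\asymp2^{\omega(D)}$. If $Q$ is unimodular and $D$ is an odd prime, the same argument also applies at $p=2$ and gives $\mathcal M=\{M,sM\}$, as used in Remark 1.2.

Put $P=(\log D)^B$ and $\delta=1/2B$. Let $\mathcal P$ be the set of primes $p\mid D$ with $p\ge(\log D)^{1/2}$. The other prime factors of $D$ have product $D^{o(1)}$. Therefore $|\mathcal P|\ge P^\delta$ and $P^{|\mathcal P|}\le D^{1/\delta}$. For $I\subset\mathcal P$ let $\tau_I$ be the permutation of $\mathcal M$ which replaces $M_p$ by $sM_p$ at the primes $p\in I$.

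Fix a real hyperplane $L_0$, and $g_\infty\in\mathbf G(\mathbb R)$ with $g_\infty^{-1}L_0=\mathbb RM_q$. For $M\in\mathcal M$ choose $g=g(M)\in\mathbf G(\mathbb A)$ with this real component and with $g_f^{-1}M_0=M$. For $p\in\mathcal P$ choose $r_p\in\mathrm O_Q(\mathbb Z_p)$ of determinant $-1$, and set
$$a_p=r_p\,g_psg_p^{-1}\in\mathbf G(\mathbb Q_p).$$
Then $(a_Ig)_f^{-1}M_0=\tau_IM$.

This family is $(P,\delta)$-admissible. Indeed, $g_psg_p^{-1}=s_u$ for a primitive $u\in\mathbb Z_p^n$ with $p$ dividing $Q(u)$ exactly once. So $\|a_p\|_p=p$. Suppose that $\operatorname{Ad}(a_p)$ preserved some $\mathfrak g_i(\mathbb Z_p)$. Then this algebra would preserve $s_u\mathbb Z_p^n$, and hence the line spanned by $u$ modulo $p$. That is impossible for large $p$, because $\mathfrak g_i$ is perfect and annihilates no non-zero vector of $V$.

Finally, the proper spinor genera in the genus form a finite elementary abelian $2$-group, on which each $\tau_{\{p\}}$ acts by a translation. The group $\{\tau_I\}$ acts freely on $\mathcal M$. Applying it to the lattice given by the hypothesis is not enough by itself, since it omits the small primes; so we also use the analogous involutions at all $p\mid D$ with $p\nmid2\operatorname{disc}(Q)$. They act by translations too, and they generate a group of order $\asymp2^{\omega(D)}$ acting freely. A subgroup of bounded index preserves the proper spinor genus. Hence
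$$\#\{M\in\mathcal M:M\text{ lies in the proper spinor genus of }M_0\}\asymp|\mathcal M|.\tag{7.1}$$

### 7.3. Proof of Theorem 1.3

Apply Theorem 1.5 to $x=g(M)\Gamma$, for any $M\in\mathcal M$. Suppose that (O) holds. Then
$$H_M(W)\le D^{o(1)},\qquad H_{\tau_{\mathcal P}M}(W)\ll D^{\beta/\delta}.$$
The lattices $\tau_{\mathcal P}M$ and $sM$ are commensurable with indices $D^{o(1)}$. Therefore
$$H_M(sWs)=H_{sM}(W)\le D^{\beta/\delta+o(1)}.$$
By Lemma 7.1, $\min(q)\ll D^{O(\beta/\delta)}$. For $\beta$ small in terms of $\varepsilon,\delta,n$, this contradicts $\min(q)\ge D^\varepsilon$.

So (E) holds for every $M\in\mathcal M$. Each $\tau_I$ permutes $\mathcal M$. Summing (E) over $\mathcal M$, we find for every smooth $f$ invariant under $\prod_pK_p$ that
$$\sum_{M\in\mathcal M}f(g(M)\Gamma)=\sum_{M\in\mathcal M}\bar f(g(M)\Gamma)+O\big(|\mathcal M|(\log D)^{-1/8}\big).\tag{7.2}$$

Apply this to
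$$f_\phi(g\Gamma)=\sum_{\sigma\in\mathrm O_Q(\mathbb Q):\ \sigma g_f^{-1}M_0=M_0}\phi(\sigma g_\infty^{-1}L_0).$$
By Witt's theorem, every isometric embedding $\iota:M_q\to M_0$ extends to exactly two elements of $\mathrm O_Q(\mathbb Q)$. So the left-hand side of (7.2) equals $2\sum_\iota\phi(\mathbb R\,\iota(M_q))$.

Since $\mathbf G(\mathbb R)\subset\mathbf G(\mathbb A)^+$, we have $\bar f_\phi=(\int\phi)\,\bar f_1$. The function $\bar f_1$ is bounded and non-negative, and it is a positive constant on the proper spinor genus of $M_0$. By (7.1), the number $\mathfrak S=\sum_{M\in\mathcal M}\bar f_1(g(M)\Gamma)$ is $\asymp2^{\omega(D)}$. Thus
$$2\sum_\iota\phi(\mathbb R\,\iota(M_q))=\mathfrak S\cdot\Big(\int\phi+O\big((\log D)^{-1/8}\big)\Big).$$
Taking $\phi=1$ gives the number of representations. Every $L\in\mathcal H_Q(q)$ arises from exactly $|\mathrm O_q(\mathbb Z)|$ embeddings, so dividing by the case $\phi=1$ gives the equidistribution statement. ∎

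## References

[AES] M. Aka, M. Einsiedler, U. Shapira, *Integer points on spheres and their orthogonal lattices*, Invent. Math. 206 (2016).

[AMW] M. Aka, A. Musso, A. Wieser, *Equidistribution of rational subspaces and their shapes*, arXiv:2103.05163.

[BBR] V. Blomer, F. Brumley, M. Radziwiłł, *Joint Linnik problems*, arXiv:2603.05609.

[BG] J. Bourgain, A. Gamburd, *Uniform expansion bounds for Cayley graphs of $\mathrm{SL}_2(\mathbb F_p)$*, Ann. of Math. 167 (2008).

[BrG] E. Breuillard, A. Gamburd, *Strong uniform expansion in $\mathrm{SL}(2,p)$*, Geom. Funct. Anal. 20 (2010).

[Cl] L. Clozel, *Démonstration de la conjecture $\tau$*, Invent. Math. 151 (2003).

[COU] L. Clozel, H. Oh, E. Ullmo, *Hecke operators and equidistribution of Hecke points*, Invent. Math. 144 (2001).

[DS] W. Duke, R. Schulze-Pillot, *Representation of integers by positive ternary quadratic forms and equidistribution of lattice points on ellipsoids*, Invent. Math. 99 (1990).

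[EL] M. Einsiedler, E. Lindenstrauss, *Rigidity of non-maximal torus actions, unipotent quantitative recurrence, and Diophantine approximations*, arXiv:2307.04163.

[ELMW] M. Einsiedler, E. Lindenstrauss, A. Mohammadi, A. Wieser, *Effective equidistribution of semisimple adelic periods and representations of quadratic forms*, arXiv:2503.21068.

[EM] A. Eskin, G. Margulis, *Recurrence properties of random walks on finite volume homogeneous manifolds*, in Random Walks and Geometry, de Gruyter, 2004.

[EV] J. Ellenberg, A. Venkatesh, *Local-global principles for representations of quadratic forms*, Invent. Math. 171 (2008).

[FT] W. Feit, J. Thompson, *On groups which have a faithful representation of degree less than $(p-1)/2$*, Pacific J. Math. 11 (1961).

[GH] N. Gill, H. Helfgott, *Growth in solvable subgroups of $\mathrm{GL}_r(\mathbb Z/p\mathbb Z)$*, Math. Ann. 360 (2014).

[GMO] A. Gorodnik, F. Maucourant, H. Oh, *Manin's and Peyre's conjectures on rational points and adelic mixing*, Ann. Sci. Éc. Norm. Supér. 41 (2008).

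[HKK] J. Hsia, Y. Kitaoka, M. Kneser, *Representations of positive definite quadratic forms*, J. Reine Angew. Math. 301 (1978).

[KPS] T. Krick, L. M. Pardo, M. Sombra, *Sharp estimates for the arithmetic Nullstellensatz*, Duke Math. J. 109 (2001).

[KS] E. Kowalski, K. Soundararajan, *Equidistribution from the Chinese Remainder Theorem*, Adv. Math. 385 (2021).

[KWY] W. Kim, A. Wieser, P. Yang, *Representations of binary quadratic forms by quaternary quadratic forms*, arXiv:2604.19437.

[Li] E. Lindenstrauss, *Adelic dynamics and arithmetic quantum unique ergodicity*, in Current Developments in Mathematics 2004, International Press, 2006.

[MOW] M. Magee, H. Oh, D. Winter, *Uniform congruence counting for Schottky semigroups in $\mathrm{SL}_2(\mathbb Z)$*, with an appendix by J. Bourgain, A. Kontorovich and M. Magee, J. Reine Angew. Math. 753 (2019).

[MV] P. Michel, A. Venkatesh, *Equidistribution, $L$-functions and ergodic theory: on some problems of Yu. Linnik*, Proc. ICM 2006.

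[No] M. Nori, *On subgroups of $\mathrm{GL}_n(\mathbb F_p)$*, Invent. Math. 88 (1987).

[PR] V. Platonov, A. Rapinchuk, *Algebraic Groups and Number Theory*, Academic Press, 1994.

[Ta] T. Tao, *Expansion in Finite Simple Groups of Lie Type*, Amer. Math. Soc., 2015.
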